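# Uniqueness and convexity of Whitham's highest wave for every period

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ehrnström and Wahlén constructed highest cusped waves of the Whitham equation as subsequential limits along a bifurcation curve. They conjectured that these waves are convex and equal $\frac\mu2-\sqrt{\pi/8}\,|x|^{1/2}+o(x)$ near the crest. We prove this conjecture for every period and for the solitary wave. In each case we show that the highest wave is unique among even waves that are monotone on a half-period. We also show that the solitary waves in this class form a single arc, from the zero solution to the highest wave. No computer assistance is used.

## 1. Introduction

The steady Whitham equation is
$$-\mu\varphi+K*\varphi+\varphi^2=0,\qquad \widehat K(\xi)=m(\xi)=\sqrt{\tanh\xi/\xi}. \tag{1}$$

Let $P\in(0,\infty]$ and $\ell=P/2$. A **wave of period $P$** is a solution $(\varphi,\mu)$ of (1) in which $\varphi\le\mu/2$ is bounded, continuous, nonconstant, even, nonincreasing on $[0,\ell)$, and $P$-periodic if $P<\infty$.

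We remove the Galilean symmetry $(\varphi,\mu)\mapsto(\varphi+1-\mu,2-\mu)$ by also requiring that $\mu\le1$ if $P<\infty$, and that $\varphi(\pm\infty)=0$ if $P=\infty$. This loses no generality (see Section 2). A wave is **solitary** if $P=\infty$, and **highest** if $\varphi(0)=\mu/2$.

### Previous results

- Ehrnström and Wahlén [EW, Theorem 6.14] proved that every sequence tending to the end of the main $P$-periodic bifurcation curve has a subsequence converging to a highest wave. That wave has exact regularity $C^{1/2}$. They posed the conjecture stated in the abstract.
- For the single period $P=2\pi$, Enciso, Gómez-Serrano and Vergara [EGV] gave a computer-assisted construction of a convex highest wave with the conjectured expansion. They have also announced computer-assisted uniqueness in that setting (see [GS]). I regard the case $P=2\pi$ as known.
- For general $P$, Ehrnström, Mæhlen and Varholm [EMV] proved that $\frac\mu2-\varphi=(\sqrt{\pi/8}+o(1))|x|^{1/2}$. Lien [L] found the leading term of every derivative, which gives convexity near the crest.
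- Solitary waves up to a highest one were constructed by Truong, Wahlén and Wheeler [TWW] and by Ehrnström, Nik and Walker [ENW]. The uniqueness results for solitary waves that I know of are local: near zero [TWW], or near numerically computed solutions [C].

### New results

**Theorem 1.** Let $P\in(0,\infty]$.

1. There is exactly one highest wave $(\varphi_P,\mu_P)$ of period $P$.
2. It satisfies $\varphi_P''>0$ on $(0,P)$.
3. There is $\eta>0$, independent of $P$, such that
$$\varphi_P(x)=\frac{\mu_P}2-\sqrt{\frac\pi8}\,|x|^{1/2}+O(|x|^{1+\eta})\qquad(x\to0).$$
4. The map $P\mapsto\mu_P/2-\varphi_P$ is continuous on $(0,\infty]$ for locally uniform convergence.

Part 1 removes the subsequence from the main theorem of [EW]: **the whole bifurcation curve converges uniformly to $(\varphi_P,\mu_P)$.**

**Theorem 2.** The map $(\varphi,\mu)\mapsto d=\mu/2-\varphi(0)$ is a bijection from the set of all solitary waves onto $[0,\frac12)$. Its inverse is continuous into $L^\infty(\mathbb R)\times\mathbb R$ and tends to $(0,1)$ as $d\to\frac12$.

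In particular, the waves of [TWW] and [ENW] lie on one arc, and their highest waves coincide. To my knowledge, Theorem 1 is new for every $P\ne2\pi$, and Theorem 2 is new. Uniqueness of the smooth periodic waves is not addressed here.

The proof of Theorem 1 has two main steps. Section 3 shows that a strictly convex highest wave excludes every other highest wave of the same period, convex or not. Sections 4 and 5 construct a convex one, by a fixed point argument in which convexity is imposed as a constraint and the constraint is then shown to be inactive.

## 2. Preliminaries

### Profiles

Put $\Lambda=\sqrt{2\pi}$ and $k_\infty=\Lambda K$. This kernel is positive and has integral $\Lambda$. For $u=\Lambda(\mu/2-\varphi)$, equation (1) reads
$$k_\infty*u-u^2=\gamma, \tag{2}$$
where $\gamma=\Lambda^2(\mu/2-\mu^2/4)$.

A **profile of period $P$** is a bounded, continuous, nonconstant, even function $u\ge0$ that is nondecreasing on $[0,\ell)$, is $P$-periodic if $P<\infty$, and solves (2) for some constant $\gamma$.

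Let $u$ be a profile and $U=\sup u$. Evaluating (2) at $0$ and at $\ell$ (as a limit if $\ell=\infty$) gives
$$\Lambda u(0)-u(0)^2\le\gamma\le\Lambda U-U^2,$$
with equality on the right if $P=\infty$. Since $u(0)<U$, it follows that
$$u(0)+U\le\Lambda,\qquad u(0)<\Lambda/2,\qquad\gamma\le\Lambda^2/4. \tag{3}$$

Thus $\varphi=\mu/2-u/\Lambda$ solves (1) exactly for the speeds $\mu_\pm=1\pm\sqrt{1-4\gamma/\Lambda^2}$. The two choices are exchanged by the Galilean symmetry. Our normalisation selects $\mu_-$ if $P<\infty$, and the root $2U/\Lambda$ if $P=\infty$. So waves correspond bijectively to profiles, and highest waves correspond to profiles with $u(0)=0$.

### Quoted results

Let $k=\sum_{n\in\mathbb Z}k_\infty(\cdot+nP)$, with $k=k_\infty$ if $P=\infty$.

**(F1)** [EW, Proposition 2.23 and Corollary 3.3]. There is a positive measure $\sigma$ on $[\pi/2,\infty)$, of mass $\Lambda$, such that
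$$k_\infty(x)=\int\tfrac s2e^{-s|x|}\,d\sigma(s).$$
For $0<x<P<\infty$,
$$k(x)=\int\frac s2\,\frac{\cosh s(x-\ell)}{\sinh s\ell}\,d\sigma(s).$$
Hence $k$ and its even-order derivatives are positive on $(0,P)$, and its odd-order derivatives are negative on $(0,\ell)$.

**(F2)** [EW, Proposition 2.4 and its proof]. One has $k_\infty=|x|^{-1/2}+R$, where
$$R(x)=-\sqrt{2/\pi}\int_0^\infty\big(1-\sqrt{\tanh\xi}\big)\,\xi^{-1/2}\cos(x\xi)\,d\xi.$$

**(F3)** [EW, Theorems 5.1 and 5.4, Remark 5.5]. Every profile is smooth on $(0,P)$. If $u(0)=0$, then $u(x)\le C|x|^{1/2}$.

**(F4)** [EMV, Main Theorem]. If $u$ is a profile with $u(0)=0$, then $u(x)/\sqrt x\to\pi/2$ as $x\downarrow0$.

**(F5)** [EW, Theorems 6.1, 6.4, 6.14 and the proof of Theorem 6.7]. For all large finite $P$, there is a continuous curve of waves of period $P$ issuing from $(0,m(2\pi/P))$, along which $\inf(\mu/2-\varphi(0))=0$.

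We use (F4) only for Theorem 1(3), and (F5) only for existence in Theorem 2.

### A quadratic inequality and compactness

For $x,y\in(0,\ell)$ put
$$\Gamma(x,y)=k(x-y)-k(x+y).$$
This kernel is symmetric. It is positive because $|x-y|<\min(x+y,P-x-y)$. We also write $\Gamma$ for the integral operator on $(0,\ell)$ with this kernel, and $\langle f,g\rangle=\int_0^\ell fg$.

A profile $u$ is locally absolutely continuous, and $u'$ is odd and integrable on $(0,\ell)$. Differentiating (2) gives
$$2uu'=\Gamma u'\quad\text{a.e. on }(0,\ell). \tag{4}$$
In particular, $u'>0$ a.e. on $(0,\ell)$.

**Lemma 3.** If $u$ is a profile and $g\ge0$ is measurable, then $\langle g,\Gamma g\rangle\le2\int_0^\ell ug^2$.

*Proof.* This is Schur's test. Multiply the inequality
$$2g(x)g(y)\le g(x)^2\frac{u'(y)}{u'(x)}+g(y)^2\frac{u'(x)}{u'(y)}$$
by $\Gamma(x,y)$, integrate, and use (4). ∎

If $P=\infty$ and $g_n=\mathbf 1_{[n,2n]}$, then
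$$\langle g_n,\Gamma g_n\rangle/\langle g_n,g_n\rangle\to\Lambda. \tag{5}$$
By Lemma 3, every solitary profile therefore satisfies
$$u(\infty)\ge\Lambda/2,\qquad\text{so that }\mu=\mu_+\ge1. \tag{6}$$

**Lemma 4.** Let $u_n$ be profiles of periods $P_n\to P\in(0,\infty]$, with $u_n(0)\to u_*$. Assume either that $u_*=0$, or that $P=\infty$ and $u_*<\Lambda/2$. Then a subsequence converges locally uniformly to a profile of period $P$.

*Proof.* By (2) and (3), $0\le u_n\le\Lambda$ and
$$|u_n(x)-u_n(y)|^2\le|u_n(x)^2-u_n(y)^2|\le\Lambda\,\|k_\infty(\cdot+x-y)-k_\infty\|_{L^1}.$$
So a subsequence converges locally uniformly. Its limit solves (2) by dominated convergence, and it remains to show that the limit is not the constant $u_*$.

Suppose it is. The difference between the kernels of periods $P_n$ and $P$ tends to zero locally uniformly on $(-P,P)$. Lemma 3 then gives $\langle g,\Gamma g\rangle\le2u_*\langle g,g\rangle$ for the indicator $g$ of any compact interval in $(0,\ell)$. This contradicts $\Gamma>0$ in the first case and (5) in the second. ∎

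## 3. One concave profile implies uniqueness

**Proposition 5.** Let $u$ be a profile of period $P$ with $u(0)=0$ and $u''<0$ on $(0,\ell)$. Then $u$ is the only profile of period $P$ that vanishes at $0$.

*Proof.* Let $\tilde u$ be any such profile. Put $v=u'$, $\tilde v=\tilde u'$ and $w=u-\tilde u$.

Concavity gives $v\le u/x$, so $uv$ and $\tilde uv$ are bounded by (F3). Since $v,\tilde v\in L^1(0,\ell)$, the integrals in the next two displays are finite. By (4) for $u$ and Lemma 3 for $\tilde u$,
$$2\int_0^\ell uv^2=\langle v,\Gamma v\rangle\le2\int_0^\ell\tilde uv^2.$$
By (4) for both profiles and the symmetry of $\Gamma$,
$$2\int_0^\ell uv\tilde v=\langle\tilde v,\Gamma v\rangle=\langle v,\Gamma\tilde v\rangle=2\int_0^\ell\tilde uv\tilde v.$$
Subtracting and integrating by parts, we obtain
$$0\ge2\int_0^\ell wv(v-\tilde v)=\int_0^\ell v\,(w^2)'=\int_0^\ell(-u'')\,w^2.$$
The boundary terms vanish because $vw^2=O(\sqrt x)$ at $0$ and $v(x)\to0$ as $x\to\ell$. Hence $w=0$. ∎

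## 4. The key inequality

Put $k_1(x)=\int_0^xk$ and $k_2(x)=\int_0^xk_1$. For $0<b<x<\ell$ define
$$A(x)=k_1(x)-xk(x)=-\int_0^xtk'(t)\,dt,\qquad D(x)=xk''(x)-k'(x),$$
$$T(b,x)=2\int_0^b(b-t)k(t)\,dt-b^2\Big(k(x)-xk'(x)+\tfrac12x^2k''(x)\Big).$$
The first term of $T$ equals $2k_2(b)$. Both $A$ and $D$ are positive, and $A$ is increasing.

### Kernel estimates uniform in the period

**Lemma 6.** Let $0<b<x<\ell/2$.

(a) If $x\le1$, then
$$A(x)\ge0.84\sqrt x,\qquad D(x)\ge\frac{5k_\infty(x)}{4x},\qquad T(b,x)\le\frac83b^{3/2}-\frac{3b^2}{2\sqrt x}.$$

(b) If $x>1$, then
$$A(x)\ge0.84,\qquad\frac{k_\infty(x)^2}{k''(x)}\le\frac18,\qquad T(b,x)\le\frac83b^{3/2}.$$

*Proof.* With $y=e^{-2\xi}$ we have $\tanh\xi=(1-y)/(1+y)$, and
$$\tfrac45y\le1-\sqrt{\tanh\xi}\le y.$$
The upper bound follows from $1-y^2\le1$. The lower bound reduces to $0.4-0.96y+0.64y^2\ge0$, which holds because the discriminant is negative. Inserting these bounds in (F2) gives
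$$R(0)\le-\tfrac45,\qquad R'(0)=0,\qquad|R''|\le\tfrac3{16}.$$
In particular, $R\le-\frac45+\frac3{32}<-0.7$ on $[0,1]$.

Write $k(t)=t^{-1/2}+R(t)+S(t)$ on $(0,P)$, where
$$S(t)=\int\frac{s\cosh st}{e^{sP}-1}\,d\sigma(s),$$
and $S=0$ if $P=\infty$. All derivatives of $S$ are nonnegative on $[0,P)$, and $S'(0)=0$. Hence $S'(t)/t$ is nondecreasing and $tS''\ge S'$.

(a) Since $k'(2x)<0$, we have $S'(2x)\le-k_\infty'(2x)\le\frac12(2x)^{-3/2}+\frac38x$. Therefore, for $0\le t\le x$,
$$S'(t)\le t\big(2^{-7/2}x^{-5/2}+\tfrac3{16}\big)\le0.28\,t\,x^{-5/2}.$$
It follows that
$$A(x)\ge\sqrt x\,\Big(1-\tfrac13\big(\tfrac3{16}+0.28\big)\Big)\ge0.84\sqrt x.$$
Next,
$$D(x)\ge\tfrac54x^{-3/2}-\tfrac38x=\frac5{4x}\big(x^{-1/2}-0.3x^2\big)\ge\frac{5k_\infty(x)}{4x}.$$

The expression $T$ is linear in $k$, so we treat the three parts of $k$ separately.

- The part $t^{-1/2}$ contributes exactly $\frac83b^{3/2}-\frac{15}8b^2x^{-1/2}$.
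- For $R$, use $R(t)\le R(0)+\frac3{32}t^2$ and $R(x)-xR'(x)=R(0)-\int_0^xtR''$. Its contribution is at most $\frac3{16}b^2\big(\frac{b^2}{12}+x^2\big)\le0.21\,b^2x^{-1/2}$.
- For $S$, use $S(t)\le S(x)$. Its contribution is at most $b^2\big(xS'-\frac12x^2S''\big)\le\frac12b^2xS'(x)\le0.14\,b^2x^{-1/2}$.

Since $\frac{15}8-0.21-0.14>\frac32$, this proves (a).

(b) By (a), $A(x)\ge A(1)\ge0.84$.

We have $k_\infty(1)\le0.3$, and $\sigma$ is supported in $[\pi/2,\infty)$. Hence $k''\ge k_\infty''\ge\frac{\pi^2}4k_\infty$, and
$$k_\infty(x)^2/k''(x)\le1.2/\pi^2<\tfrac18.$$

Also $k_\infty(t)\le0.3e^{-\pi(t-1)/2}$ for $t\ge1$. Together with $R<0$ on $[0,1]$, this gives $k_\infty(t)\le t^{-1/2}$ for all $t>0$. Since $S$ is nondecreasing, $k(t)-k(x)\le t^{-1/2}$ for $t\le x$. Thus
$$T(b,x)\le2\int_0^b(b-t)\big(k(t)-k(x)\big)\,dt\le\tfrac83b^{3/2}.\qquad∎$$

### Concave functions

Let $\mathcal C$ be the set of bounded, continuous, concave, nondecreasing functions $u\not\equiv0$ on $[0,\ell]$ with $u(0)=0$. We extend them evenly and $P$-periodically. When $\ell=\infty$, the endpoint $\ell$ is omitted from all intervals.

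Each $u\in\mathcal C$ has a representation
$$u(x)=\int_{(0,\ell]}\min(x,b)\,dq(b)\qquad(0\le x\le\ell)$$
with a positive measure $q$. Its right derivative on $(0,\ell)$ is $v(x)=q((x,\ell])$.

The periodic extension of $\min(|x|,b)$ has second derivative $2\delta_0-\delta_b-\delta_{-b}$, repeated periodically. Consequently
$$H:=k_\infty*u-(k_\infty*u)(0)=\int H_b\,dq(b),$$
where $H_b$ and its first two derivatives are
$$\begin{aligned}
H_b(x)&=2k_2(x)+2k_2(b)-k_2(x-b)-k_2(x+b),\\
G_b(x)&=2k_1(x)-k_1(x-b)-k_1(x+b)=\int_0^b\Gamma(x,y)\,dy,\\
E_b(x)&=2k(x)-k(x-b)-k(x+b).
\end{aligned}$$
We set $E_b(b)=-\infty$, and define
$$G=\int G_b\,dq=\Gamma v,\qquad E=\int E_b\,dq,\qquad z=\sqrt H.$$
Thus $u$ is a profile exactly when $z=u$.

We need the following regularity. The function $v$ is integrable, and it is bounded away from the origin. So $G=H'$ is continuous on $(0,\ell]$, and it is positive on $(0,\ell)$.

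Now let $x$ range over a compact interval $[\alpha,\beta]\subset(0,\ell]$. For $b\le\alpha/2$ we have $-Cb^2\le E_b(x)\le0$. The set $\{b>\alpha/2\}$ has finite $q$-measure, and on it $E_b(x)\le2k(\alpha)$ and $\int_\alpha^\beta|E_b|\le C$. By Fatou's lemma, $E$ is upper semicontinuous on $(0,\ell]$, with values in $[-\infty,\infty)$. By Fubini's theorem, $G$ is locally absolutely continuous, with $G'=E$ a.e. Hence $z'$ is locally absolutely continuous, and
$$2zz''=E-2(z')^2\quad\text{a.e.} \tag{7}$$

We will also use the identity
$$g(x+b)+g(x-b)-2g(x)=\int_{-b}^b(b-|t|)\,g''(x+t)\,dt,$$
whose right side is at least $b^2g''(x)$ when $g''$ is convex. By (F1), for $0<b<x<\ell$ this gives
$$H_b(x)\le2k_2(b)-b^2k(x),\qquad E_b(x)\le-b^2k''(x). \tag{8}$$
For $0<b\le x\le\ell/2$ it gives
$$G_b(x)\ge-b^2k'(x). \tag{9}$$

**Proposition 7.** Let $u\in\mathcal C$ and $x\in(0,\ell)$. Suppose that $z(x)\ge u(x)$ and $z'(x)=v(x)$. Then
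$$E(x)<2v(x)^2.$$
Consequently, for some $\varepsilon>0$, one has $z''\le-\varepsilon$ a.e. near $x$.

*Proof.* The last statement follows from the first by (7) and upper semicontinuity.

All functions below are evaluated at $x$ unless indicated. We have $v=z'>0$, $H=z^2$ and $G=2zv$. Suppose, for a contradiction, that $E\ge2v^2$. Then $q(\{x\})=0$. Put
$$Y=z-xv,\qquad M=\int_{(0,x)}b^2\,dq(b).$$
Since $Y\ge u-xv=\int_{(0,x)}b\,dq$, we have
$$M\le xY,\qquad\int_{(0,x)}b^{3/2}\,dq\le\sqrt{YM}. \tag{10}$$

*Step 1: upper bounds for $v$ and $M$.* If $P<\infty$, the function $b\mapsto k(b-x)+k(b+x)$ is convex on $(x,P-x)$ and symmetric about $\ell$. So for $b>x$,
$$E_b\le2h,\qquad h:=k(x)-k(\ell-x).$$
If $P=\infty$, the same bound holds with $h=k(x)$. Together with (8), this yields
$$2v^2\le E\le2hv-k''M.$$
Hence $h\ge v>0$, which forces $x<\ell/2$. Since $S$ is nondecreasing, $h\le k_\infty(x)$. Therefore
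$$v\le k_\infty(x),\qquad M\le\frac{k_\infty(x)^2}{2k''(x)}. \tag{11}$$

*Step 2: a lower bound for $Y$.* For $b>x$, convexity of $k$ gives
$$G_b-xE_b=2A+x\big(k(b-x)+k(b+x)\big)-\int_{b-x}^{b+x}k\ \ge\ 2A.$$
For $b<x$, (8) and (9) give $G_b-xE_b\ge b^2D$. Hence
$$2vY=G-2xv^2\ge G-xE\ge2Av+DM.$$
That is,
$$Y\ge A+\frac{DM}{2v}. \tag{12}$$

*Step 3: an upper bound for $Y$.* Let $J_b(t)=H_b(t)-tG_b(t)+\frac12t^2E_b(t)$. Then $J_b(0+)=0$, and for $0<t<b$,
$$J_b'(t)=\tfrac12t^2\big(2k'(t)+k'(b-t)-k'(b+t)\big)\le0.$$
So $J_b(x)\le0$ for $b>x$. For $b<x$, (8) and (9) give $J_b(x)\le T(b,x)$. Hence
$$Y^2=H-xG+x^2v^2\le\int J_b(x)\,dq(b)\le\int_{(0,x)}T(b,x)\,dq(b). \tag{13}$$

*Step 4: the case $x>1$.* Lemma 6(b), (10) and (13) give $Y^2\le\frac83\sqrt{YM}$. By (11), $M\le\frac1{16}$. Thus $Y^3\le\frac{64}9M\le\frac49$. But (12) gives $Y^3\ge0.84^3>\frac12$, a contradiction.

*Step 5: the case $x\le1$.* By (10) and (12) we may write $M=t^2xY$ with $t\in[0,1]$. Lemma 6(a) and (11) give $D/(2v)\ge5/(8x)$. Then (12) and (13) yield
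$$Y\big(1-\tfrac58t^2\big)\ge0.84\sqrt x,\qquad Y\le\sqrt x\,\big(\tfrac83t-\tfrac32t^2\big).$$
Therefore
$$p(t):=\big(1-\tfrac58t^2\big)\big(\tfrac83t-\tfrac32t^2\big)\ge0.84.$$
However, $p''=-3-10t+\frac{45}4t^2<0$ on $[0,1]$, and
$$p(\tfrac47)=\tfrac{1976}{2401}<0.823,\qquad0<p'(\tfrac47)=\tfrac{20}{1029}<0.02.$$
The tangent line at $\frac47$ gives $p\le0.823+\frac37\cdot0.02<0.84$ on $[0,1]$. This is again a contradiction. ∎

## 5. Construction of a concave profile

**Proposition 8.** For every $P\in(0,\infty]$ there is a profile with $u(0)=0$ and $u''<0$ on $(0,P)$.

*Proof.* In Steps 1–3 we assume $P<\infty$. The positive constants $c,c_1,C$ may depend on $P$, but not on $u$.

*Step 1: bounds on $z$.* Let $u\in\mathcal C$ with $u\le\Lambda$. Put
$$N(u)=\int b^2\,dq=2\int_0^\ell t\,v(t)\,dt=2\int_0^\ell\big(u(\ell)-u(t)\big)\,dt,$$
$$Q(x)=\int\min(x,b)^2\,dq(b)\ge(x/\ell)^2N(u).$$

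The function $k_2$ is convex on $\mathbb R$, and $H_b(x)$ is symmetric in $b$ and $x$. Hence
$$H_b(x)\le2k_2(\min(x,b))\le C\min(x,b)^{3/2}.$$
It follows that $H\le C\sqrt{uQ}$ and $H\le C\sqrt x\,u$. Also $H\le k_\infty*u\le\Lambda^2$. Thus
$$z(x)\le\min(\Lambda,Cx^{1/4}). \tag{14}$$

For $x\le\ell/2$, (9) and the monotonicity of $G_b$ in $b$ give $G_b(x)\ge|k'(x)|\min(x,b)^2$. Since $|k'(x)|\ge cx^{-3/2}$ on this range,
$$G(x)\ge cx^{-3/2}Q(x)\ge cN(u)^{3/4}Q(x)^{1/4}.$$
Dividing by $2\sqrt H$, we obtain
$$z'(x)\ge c\,N(u)^{3/4}\,u(x)^{-1/4}\qquad(0<x\le\ell/2). \tag{15}$$
In particular, $z'(x)\to\infty$ as $x\downarrow0$.

*Step 2: a fixed point.* Define
$$(\Psi u)(x)=\int_0^x\min_{0<y\le t}z'(y)\,dt.$$
The minimum is attained, by (15) and the continuity of $z'$. We have $\Psi u\in\mathcal C$ and $\Psi u\le z\le\Lambda$. By (15), $N(\Psi u)\ge c_1N(u)^{3/4}$. So, for small $\delta>0$, the map $\Psi$ preserves the nonempty closed convex set
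$$X=\{u\in\mathcal C:\ u\le\Lambda,\ N(u)\ge\delta\}\subset C[0,\ell].$$
By concavity and (14), $|\Psi u(x)-\Psi u(y)|\le C|x-y|^{1/4}$. Hence $\Psi(X)$ is relatively compact.

To prove that $\Psi$ is continuous, let $u_n\to u$ in $X$. Then $H_n\to H$ uniformly. By concavity $v_n\to v$ a.e. Also $\int v_n\to\int v$, so $v_n\to v$ in $L^1$ by Scheffé's lemma.

Fix $\alpha\in(0,\ell)$. The kernel $\Gamma$ is bounded on $[\alpha,\ell]\times(0,\alpha/2]$. Since $v_n(y)\le\Lambda/y$, we have $v_n\to v$ in $L^3(\alpha/2,\ell)$, while $\Gamma(x,\cdot)$ is bounded in $L^{3/2}$ uniformly in $x$. Hence $G_n\to G$ and $z_n'\to z'$ uniformly on $[\alpha,\ell]$.

By (15) and the equicontinuity of $(u_n)$, we have $z_n'(y)\to\infty$ as $y\downarrow0$, uniformly in $n$. So the minima in the definition of $\Psi u_n$ converge for each $t$, and they are uniformly bounded for $t\ge\alpha$. Their integrals over $(0,\alpha)$ are at most $C\alpha^{1/4}$. Since $\alpha$ is arbitrary, $\Psi u_n\to\Psi u$ uniformly.

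Schauder's theorem now gives $u\in X$ with $\Psi u=u$.

*Step 3: the fixed point is a profile.* We have $u\le z$ and $v(t)=\min_{(0,t]}z'$. Suppose that $v(t)<z'(t)$ for some $t\in(0,\ell)$. Then the minimum is attained at some $x<t$, and $v(x)=z'(x)$. By Proposition 7, $z'$ is strictly decreasing near $x$. This contradicts minimality. Hence $v=z'$ and $u=z$, so $u$ is a profile.

*Step 4: infinite period.* Apply Lemma 4 to the profiles just constructed, with $P_n\to\infty$. The limit is a profile of period $\infty$ that belongs to $\mathcal C$.

*Step 5: strict concavity.* For a profile $u\in\mathcal C$ we have $z=u$. So Proposition 7 applies at every point of $(0,\ell)$. Since $u$ is smooth there, $u''<0$ on $(0,\ell)$.

If $P<\infty$, strict convexity of $k$ gives $E_b(\ell)<0$ for all $b$, so $E(\ell)<0$. By (7), upper semicontinuity and the smoothness of $u$, we get $u''(\ell)<0$. Reflection about $\ell$ covers the rest of $(0,P)$. ∎

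Propositions 5 and 8 prove parts 1 and 2 of Theorem 1. Part 4 follows from Lemma 4 and uniqueness.

## 6. The expansion at the crest

We now prove Theorem 1(3). The argument adapts an observation of [EGV]: with the weight $|x|$, the linearised operator has norm slightly below one.

Put
$$\Phi(\tau)=(1+\tau)^{-1/2}+|1-\tau|^{-1/2}-2\tau^{-1/2},\qquad I(\alpha)=\int_0^\infty|\Phi(\tau)|\,\tau^\alpha\,d\tau.$$
Since $\Phi=O(\tau^{-5/2})$ at infinity, $I$ is continuous on $[\frac12,\frac32)$. We have
$$\int_0^\infty\Phi\,\tau^{1/2}\,d\tau=\frac\pi2,\qquad\int_0^\infty\Phi\,\tau\,d\tau=\frac83. \tag{16}$$
The first identity is [EMV, Lemma 2.1]. The second follows by direct integration.

**Lemma 9.** $I(\frac12)<\pi$ and $I(1)<\pi$.

*Proof.* The function $\Phi$ is increasing on $(0,1)$ and positive on $(1,\infty)$. Moreover,
$$-0.053<\Phi(\tfrac{16}{25})=\tfrac5{\sqrt{41}}-\tfrac56<0<\sqrt{\tfrac35}+\sqrt3-\sqrt6=\Phi(\tfrac23).$$
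So $\Phi<0$ exactly on an interval $(0,\tau_0)$, where $\frac{16}{25}<\tau_0<\frac23$.

On $(0,1)$ we have $-\Phi\le2\tau^{-1/2}-2$. Hence
$$I(\tfrac12)\le\frac\pi2+2\int_0^1(2-2\sqrt\tau)\,d\tau=\frac\pi2+\frac43<\pi.$$

For $t\le1$,
$$-\int_0^t\Phi\,\tau\,d\tau=\tfrac43t^{3/2}-\tfrac83+\tfrac23\Big((2-t)\sqrt{1+t}+(2+t)\sqrt{1-t}\Big).$$
At $t=\frac{16}{25}$ this equals $(68\sqrt{41}-348)/375<0.234$. The interval $(\frac{16}{25},\tau_0)$ adds at most $\frac2{75}\cdot\frac23\cdot0.053<0.001$. Thus $I(1)<\frac83+0.47<\pi$. ∎

Fix $\eta\in(0,\frac12)$ such that $I(1+\eta)<\pi$. Let $u$ be the profile with $u(0)=0$. Equation (2) says that
$$u(x)^2=\int_0^\infty\big(k_\infty(y+x)+k_\infty(y-x)-2k_\infty(y)\big)\,u(y)\,dy.$$
By (F1) and (F2), $R''\in L^1(\mathbb R)$. So the contribution of $R$ is at most $\Lambda\|R''\|_{L^1}x^2$ in absolute value. For $x>0$ we obtain
$$u(x)^2=\sqrt x\int_0^\infty\Phi(\tau)\,u(\tau x)\,d\tau+O(x^2).$$
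By (16), $\psi(x)=\frac\pi2\sqrt x$ satisfies the same equation with no error term. Hence $\rho=u-\psi$ satisfies
$$\big(u(x)+\psi(x)\big)\rho(x)=\sqrt x\int_0^\infty\Phi(\tau)\,\rho(\tau x)\,d\tau+O(x^2). \tag{17}$$

By (F4), $(u+\psi)/\sqrt x\to\pi$. So there are $x_0\in(0,1)$ and $\theta<1$ such that
$$\max\{I(\tfrac12),I(1+\eta)\}\sqrt x\le\theta\,\big(u(x)+\psi(x)\big)\qquad(0<x\le x_0).$$
Since $|\rho|\le C\sqrt x$ on $(0,\infty)$, the quantity
$$B_\varepsilon=\sup_{x>0}\frac{|\rho(x)|}{x^{1+\eta}+\varepsilon\sqrt x}$$
is finite for each $\varepsilon>0$. For $x\le x_0$, (17) gives
$$|\rho(x)|\le\theta B_\varepsilon\big(x^{1+\eta}+\varepsilon\sqrt x\big)+Cx^{3/2}.$$
For $x\ge x_0$ we have $|\rho(x)|\le Cx^{1+\eta}$. Therefore $B_\varepsilon\le\theta B_\varepsilon+C$, with $C$ independent of $\varepsilon$.

Letting $\varepsilon\to0$ gives $|\rho(x)|\le Cx^{1+\eta}/(1-\theta)$. Since $\frac\pi{2\Lambda}=\sqrt{\pi/8}$, this completes the proof of Theorem 1. ∎

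## 7. Proof of Theorem 2

We have $d=u(0)/\Lambda$, so $d\in[0,\frac12)$ by (3).

**Injectivity.** The argument is modelled on the Hamiltonian identities of Cabré and Sire [CS] and of Frank, Lenzmann and Silvestre [FLS] for the fractional Laplacian. Here (F1) takes the place of their extension problem.

Let $u_1,u_2$ be solitary profiles with $u_1(0)=u_2(0)$. Put $w=u_1-u_2$ and $a=u_1+u_2$, and let $w_\infty,a_\infty$ be their limits at infinity. Then $w(0)=0$, $w'\in L^1(\mathbb R)$, and
$$k_\infty*w=aw+\text{const}.$$

Let $W_s=\frac s2e^{-s|\cdot|}*w$, so that $k_\infty*w=\int W_s\,d\sigma(s)$. Since $W_s''=s^2(W_s-w)$,
$$\big(W_s^2-s^{-2}(W_s')^2\big)'=2wW_s'.$$
We have $W_s'(0)=0$, while $W_s\to w_\infty$ and $W_s'\to0$ at infinity. Hence
$$2\int_0^\infty wW_s'=w_\infty^2-W_s(0)^2\le w_\infty^2.$$

Integrate this against $\sigma$. Fubini's theorem applies because $\|W_s'\|_{L^1}\le\|w'\|_{L^1}$. Using $2w(aw)'=(aw^2)'+a'w^2$, we get
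$$\Lambda w_\infty^2\ge2\int_0^\infty w\,(aw)'=a_\infty w_\infty^2+\int_0^\infty a'w^2.$$
By (6), $a_\infty\ge\Lambda$. By (4), $a'>0$ a.e. on $(0,\infty)$. Therefore $w=0$.

**Surjectivity.** The value $d=0$ is attained by Theorem 1. For $0<d<\frac12$ we use a long-period limit, as in [ENW].

For large $P$ we have $m(2\pi/P)/2>d$. By (F5) and the intermediate value theorem, there is then a profile of period $P$ with $u(0)=\Lambda d$. Letting $P\to\infty$ in Lemma 4 gives a solitary profile $u_d$ with $u_d(0)=\Lambda d$.

**Continuity.** By Lemma 4 and injectivity, $d\mapsto u_d$ is continuous for locally uniform convergence. Hence the constant $\gamma$ in (2) is continuous in $d$. By (6), so are $\mu=\mu_+$ and $u_d(\infty)=\Lambda\mu/2$.

The functions $u_d$ are monotone on $[0,\infty)$. So locally uniform convergence, together with convergence of the limits at infinity, gives uniform convergence.

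Finally, (3) and (6) give $1\le\mu\le2-2d$, and so
$$0\le\varphi\le\mu/2-d\le1-2d.$$
Hence $(\varphi,\mu)\to(0,1)$ as $d\to\frac12$. ∎
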